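\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\on}{\operatorname}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bJ}{\mathbb{J}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Gn}{\mathbb{G}_n}
\newcommand{\CP}{\mathbb{CP}^\infty}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Jt}{J^{\mathrm{top}}}
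\newcommand{\wt}{\widetilde}
\newcommand{\ul}{\underline}

\begin{document}
\title{The dualizing sphere of a $p$-adic Lie group\\ and the image of $J$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

For a closed real manifold $M$, Atiyah duality identifies the twist in Poincar\'e duality over the sphere spectrum with $\bS^{TM}$. Much of the force of this statement comes from the fact that one can compute with such a twist. It is the value of the classical J-homomorphism on a class in topological K-theory. So Adams operations decide whether it is trivial, and Thom isomorphisms say when a given cohomology theory cannot see it.

Now let $G$ be a $p$-adic Lie group of dimension $d$ with adjoint representation $\fg$. Let $\bS$ be the $p$-complete sphere, and let $\omega_G=f^!\bS$ be the dualizing sheaf of $f:BG\to\ast$. The main theorem of Clausen's paper \cite{Cla25} is the linearization
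$$\omega_G\simeq\bS^{\fg}.$$
Here $\bS^V$, for a $\Qp$-vector bundle $V$, is defined to be the dualizing sphere of the additive group of $V$. Thus the right hand side is again a dualizing object, and it remains to say which sphere bundle it is.

\begin{remark}
The following was known. The $\Z_p$-homology of $\bS^V$ is given by the determinant \cite[\S10]{Cla25}. On a discrete group preserving a $\Z[1/p]$-lattice in $V$, the reciprocity law of \cite{Cla12}, \cite[\S11]{Cla25} turns $\bS^V$ into a real representation sphere. Beaudry--Goerss--Hopkins--Stojanoska \cite{BGHS22} prove and exploit this for finite subgroups of $G$. But $G$ itself rarely preserves such a lattice. It was left open in \cite{Cla12} whether the $p$-adic J-homomorphism produces classes of chromatic height greater than one, and \cite{Cla25} closes by asking for its orientation properties.
\end{remark}

We compute the twist on the whole group, for every $G$, compact or not, and every odd prime $p$. Write $j$ for the connective cover of $L_{K(1)}\bS$. A $\Qp$-vector bundle $V$ on a base $X$ has three characteristic classes:
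\begin{itemize}
\item $\epsilon(V)\in H^1(X;\Fp^\times)$, the unit part of $\det V$ reduced mod $p$;
\item $a(V)\in KO^0(X;\Z_p)$, half of the real class underlying $[V\otimes\Cp]-\on{rk}V$;
\item $b(V)\in j^1(X)$, a higher version of $\log\det V$.
\end{itemize}
Our main result, Theorem \ref{main}, is the formula
$$\omega_G\;\simeq\;\Sigma^d\,\bS^{\epsilon(\fg)}\otimes\bS^{a(\fg)}\otimes\sigma(b(\fg)).$$
The first factor is a twist by Teichm\"uller units, the second is the classical J-homomorphism applied to $a(\fg)$, and $\sigma$ is a fixed section of Rezk's $K(1)$-local logarithm.

The last factor disappears when $\fg$ is self-dual, for instance when $G$ is open in a reductive group. In that case \emph{$\omega_G$ is the sphere bundle of an explicit virtual real vector bundle}, just as for a manifold. In general the last factor is needed (Example \ref{needed}). But $\bS^V$ is always determined by its $K(1)$-localization, so higher chromatic classes never appear.

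The formula is concrete enough to settle the case of most interest. For the extended Morava stabilizer group $\Gn$ at an odd prime, Theorem \ref{morava} says that
$$\omega_{\Gn}\simeq\Sigma^{n^2}\bS\quad\Longleftrightarrow\quad n\le p-2 .$$
Hence Morava E-theory is equivariantly self-dual, with shift $-n^2$ and no further twist, for all $n\le p-2$. A dimension count gives this only for $n^2<2p-2$. In the other direction, the twist is nontrivial for all $n\geq p-1$, even when $\Gn$ has no $p$-torsion and finite subgroups see nothing.

The argument has three parts.
\begin{enumerate}
\item Rigidity reduces us from continuous to discrete groups, and so to a map out of the spectrum $K(\Qp)$.
\item We show that the component of this map in the cokernel of $J$ is null as a map of spaces. This is the central point. The relevant summands of $K(\Qp)$ can be tested on $B\Z/p$ and on $\Sigma\CP_+$, and on these spaces the cokernel of $J$ has no cohomology in the degree we need.
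\item For $\Gn$ we must show that a Chern class of a torsion-free group is nonzero. We move it to $\GL_n(\Z_p)$ through the Lubin--Tate and Drinfeld towers.
\end{enumerate}

\begin{remark}
Two things are not achieved. We prove nothing at $p=2$, where the splitting of $K(\Qp)$ that we use is unavailable. And part 2 gives a homotopy of maps of spaces rather than of spectra, so our equivalences are not claimed to be canonical.
\end{remark}

\section{Preliminaries on characteristic classes}

From now on $p$ is odd, and $\bS,ko,ku,KO,KU,MU$ are $p$-completed. We put $\bJ=L_{K(1)}\bS$ and $j=\tau_{\ge0}\bJ$, and we abbreviate $\tau_{\ge1}E$ to $\wt E$. Let $K$ be the $p$-completion of $K(\Qp)$.

We work over light condensed anima $X$, as in \cite{Cla25}. Say that a spectrum $E$ has \emph{finite type} if its homotopy groups are finitely generated $\Z_p$-modules. For such $E$, let $\ul E$ be the $p$-completion of the constant sheaf on $E$. Its homotopy sheaves are the profinite groups $\pi_iE$. Put $E^i(X)=\pi_{-i}\Gamma(X;\ul E)$. This is ordinary $E$-cohomology when $X$ is an anima, and continuous cohomology when $X=BG$.

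\begin{lemma}\label{classify}
Let $R$ be an $E_\infty$-ring of finite type with $\pi_0R=\Z_p$, and let $P_R$ be the $p$-completion of $\Sigma\on{gl}_1R$. The group of isomorphism classes of $\ul R$-modules on $X$ which are locally isomorphic to $\ul R$ is
$$H^1(X;\Fp^\times)\oplus P_R^0(X).$$
\end{lemma}
\begin{proof}
By descent, such modules are torsors under the sheaf $\mathcal G$ of units of $\ul R$. The homotopy sheaves of the fiber $\mathcal G'$ of $\mathcal G\to\Fp^\times$ are finitely generated $\Z_p$-modules with their profinite topology. So $\mathcal G'$ is the $p$-completion of $\mathcal G$, and $\mathcal G=\Fp^\times\oplus\mathcal G'$. For the same reason, the map to $\mathcal G'$ from the constant sheaf on $\mathcal G'(\ast)$ is an equivalence mod $p$. Thus $\Sigma\mathcal G'=\ul{P_R}$.
\end{proof}

We write $P=P_{\bS}$. For $\epsilon\in H^1(X;\Fp^\times)$, we write $\bS^\epsilon$ for the sheaf classified by $(\epsilon,0)$.

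Let $F$ be $\Qp$ or $\Cp$. An $F$-vector bundle of rank $d$ on $X$ is a map from $X$ to the condensed anima $B_d=\ast/\GL_d(F)$. Let $B_d^\delta$ be the classifying anima of the underlying discrete group.

\begin{definition}
A \emph{stable class} with values in $E$ is an element of $\varprojlim_dE^0(B_d)$. Equivalently, it is a natural assignment $V\mapsto x(V)\in E^0(X)$ with $x(V\oplus F)=x(V)$.
\end{definition}

The next lemma is a variant of Suslin's argument in \cite{Sus84}.

\begin{lemma}\label{rigid}
For $E$ of finite type, the map $\varprojlim_dE^0(B_d)\to\varprojlim_dE^0(B_d^\delta)$ is bijective. The same holds for $B_d\times B_d$, that is, for classes depending on two bundles and stable in each.
\end{lemma}
\begin{proof}
Let $B$ and $B^\delta$ be the colimits over $d$. The $i$-th mod $p$ homology sheaf of $B$ is the sheafification of
$$S\mapsto H_i(\GL_\infty(\on{Cont}(S,F));\Fp).$$
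The ring $A$ of germs of continuous functions at a point of a profinite set $S$ is a henselian local $F$-algebra with residue field $F$. Gabber's rigidity theorem \cite{Gab92} says that $K(A)/p\simeq K(F)/p$, and so $\GL_\infty(F)\to\GL_\infty(A)$ is a mod $p$ homology isomorphism. Hence $B^\delta\to B$ is an isomorphism on mod $p$ homology sheaves. The cofiber of $\Sigma^\infty_+B^\delta\to\Sigma^\infty_+B$ is connective, so it vanishes mod $p$. Therefore $E^0(B)=E^0(B^\delta)$.

The $E$-cohomology groups of any anima are profinite, being the limits of their values on finite subcomplexes. So there is no $\lim^1$ term, and $E^0(B^\delta)=\varprojlim E^0(B_d^\delta)$. Thus the composite
$$E^0(B)\to\varprojlim E^0(B_d)\to\varprojlim E^0(B_d^\delta)$$
is bijective. The first map is onto by the Milnor sequence, and the claim follows. For two variables use that $B^\delta\times B^\delta\to B\times B$ is again a mod $p$ homology isomorphism.
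\end{proof}

So stable classes can be defined, and identities between them checked, on discrete groups.

\begin{example}\label{classes}
For $F=\Qp$, the tautological maps $B_d^\delta\to\Omega^\infty\wt K$ define a stable class $\langle V\rangle\in\wt K^0(X)$.

For $F=\Cp$, fix an isomorphism of fields $\Cp\cong\mathbb C$. A representation of a discrete group then gives a flat complex vector bundle. Its K-theory class and the power sums of its Chern roots extend to classes
$$[W]\in KU^0(X),\qquad s_k(W)\in H^{2k}(X;\Fp),$$
with $s_0=\on{rk}$, such that $[W]-\on{rk}W$ and the $s_k$ for $k\geq1$ are stable. The usual identities persist:
\begin{enumerate}
\item $[W]$ and $s_k(W)$ are additive, and $s_k(W^\ast)=(-1)^ks_k(W)$;
\item $[W\otimes W']=[W][W']$ and $s_k(W\otimes W')=\sum_i\binom ki s_i(W)s_{k-i}(W')$;
\item for $k$ prime to $p$, $\psi^k[W]$ is the $k$-th Newton polynomial in the $[\Lambda^iW]$.
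\end{enumerate}
Indeed, granting the earlier identities, the difference of the two sides of each one is a stable class which vanishes on discrete groups.
\end{example}

\section{The $p$-adic J-homomorphism after $K(1)$-localization}

We take the following from \cite[\S\S10--11]{Cla25}. The invertible sheaf $\bS^V$ commutes with pullback, takes sums to tensor products, and is $\Sigma\bS$ for the trivial line. Over a point, $V\mapsto\bS^V$ extends to a map of spectra $K(\Qp)\to\on{pic}(\bS)$. On $\pi_1$ this map is $x\mapsto xp^{-v_p(x)}$.

Let $J:K\to\on{pic}(\bS)^\wedge_p$ be its $p$-completion, and let $\Jt:ko\to\on{pic}(\bS)^\wedge_p$ be the classical J-homomorphism. Both send $1$ to $\Sigma\bS$. We keep the same name for a map and for its connected cover, as in $J:\wt K\to P$. For $\xi\in\wt{ko}^0(X)$ we write $\bS^\xi$ for the sheaf classified by $\Jt(\xi)$.

We also need two standard results.
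\begin{enumerate}
\item[(K)] Put $L=L_{K(1)}K$. The map $K\to L$ is an isomorphism on $\pi_i$ for $i\ge1$, and $L\simeq\bJ\oplus\Sigma\bJ\oplus\Sigma KU$. This is due to B\"okstedt--Madsen, Dwyer--Mitchell and Hesselholt--Madsen; see \cite{BM94}, \cite[\S13]{DM98}, \cite{HM03}.
\item[(R)] The $K(1)$-localization of $\on{pic}(\bS)$ is $\Sigma\bJ$. The resulting logarithm $\lg:P\to\Sigma j$ factors through $P_{\bJ}$. On $\pi_1$ it is the isomorphism $1+p\Z_p\to\Z_p$ given by $x\mapsto\frac1p\log(x^{p-1})$. See \cite[Thm.\ 1.9]{Rez06}.
\end{enumerate}
Following \cite{Cla12}, we use (R) to study $J$. The $K(1)$-localizations of $J$ and $\Jt$ are maps
$$\kappa:L\to\Sigma\bJ,\qquad\theta:KO\to\Sigma\bJ .$$
Let $u\in1+p\Z_p$ be the element with logarithm $1$ in the sense of (R), and let $[u]\in\pi_1L$ be its class. Then $\kappa[u]=1$. The embedding $\Qp\subset\Cp\cong\mathbb C$ gives a map $\iota:L\to KU$ with $\iota(1)=1$. The splitting in the next lemma can also be found in \cite[\S2]{BM19}.

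\begin{lemma}\label{split}
The splitting in (K) can be chosen so that its first two summands are given by $1\in\pi_0L$ and $[u]\in\pi_1L$. A map from $L$ to $KU$ or $KO$ is determined by its value on $1$. A map $L\to\Sigma\bJ$ is determined by its values on $1$ and $[u]$.
\end{lemma}
\begin{proof}
Recall that $KU^\ast KU$ is even, with $KU^0KU=\Z_p[[\Z_p^\times]]$, and that $KO$ is a summand of $KU$. Also $\bJ$ is the fiber of $\psi^k-1$ on $KU$, for a topological generator $k$ of $\Z_p^\times$, and $\psi^k-1$ is a nonzerodivisor in $KU^0KU$. It follows that every map from $\Sigma KU$ to $KU$, $KO$ or $\Sigma\bJ$ is null. Moreover $\pi_1KU=\pi_1KO=\pi_1\bJ=0$.

Start with any splitting as in (K). The map $\iota$ kills the last two summands, so the $\bJ$-coordinate of $1$ is a unit. The $\bJ$-coordinate of $[u]$ is zero. The map $\kappa$ kills the last summand, so the $\Sigma\bJ$-coordinate of $[u]$ is a unit. Hence $1$, $[u]$ and the given inclusion of $\Sigma KU$ form a triangular matrix with invertible diagonal. This proves the first claim, and the others now follow from the first paragraph.
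\end{proof}

\begin{definition}
Let $r:KU\to KO$ be realification. Put
$$a=\tfrac12r\iota:L\to KO,\qquad b=\kappa-\theta a:L\to\Sigma\bJ .$$
For a $\Qp$-vector bundle $V$, put $a(V)=a\langle V\rangle\in\wt{ko}^0(X)$ and $b(V)=b\langle V\rangle\in j^1(X)$. Let $\epsilon(V)$ be the class given by the character $g\mapsto p^{-v_p(\det g)}\det g \bmod p$. Finally, let $\sigma$ be the composite
$$\Sigma j\xrightarrow{[u]}\wt K\xrightarrow{J}P .$$
\end{definition}

We have $\lg\circ\,\sigma=\on{id}$, because $\kappa[u]=1$. Note that $b$ can be described without mentioning $J$. Since $\kappa(1)=\theta(1)$ and $a[u]=0$, it is the unique map with $b(1)=0$ and $b[u]=1$.

\begin{lemma}\label{symmetry}
Let $V$ be a $\Qp$-vector bundle.
\begin{enumerate}
\item $a(V^\ast)=a(V)$, $b(V^\ast)=-b(V)$ and $\epsilon(V^\ast)=-\epsilon(V)$.
\item $[V\otimes\Cp]$ is fixed by $\psi^k$ for all $k\in\Z_p^\times$, and $s_i(V\otimes\Cp)=0$ for $0<i<p-1$.
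\end{enumerate}
\end{lemma}
\begin{proof}
Dualizing vector spaces induces a self-map of $L$ which fixes $1$ and sends $[u]$ to $-[u]$. By Lemma \ref{split} it fixes $a$ and negates $b$. The same lemma gives $\psi^k\iota=\iota$. Since $\psi^k$ multiplies $s_i$ by $k^i$, all the claims hold for discrete groups. Now apply Lemma \ref{rigid}.
\end{proof}

Part 2 is a form of Grothendieck's restriction on the Chern classes of representations \cite{Gro68}.

\section{Interlude on maps to the cokernel of $J$}

Let $Z$ be the fiber of $\lg:P\to\Sigma j$. The section $\sigma$ gives $P\simeq\Sigma j\oplus Z$, and $\pi_1Z=0$. All of the higher chromatic part of $P$ lies in $Z$. We do not know the maps of spectra from $\wt K$ to $Z$, but we only need their underlying maps of spaces.

We use the following observation twice. Suppose $T$ is a pointed space and $\Sigma^\infty T\to E$ is a map such that $\Omega^\infty\Sigma^\infty T\to\Omega^\infty E$ has a section after $p$-completion. If $[\Sigma^\infty T,Z]=0$, then every map of spectra $E\to Z$ is null on $\Omega^\infty$.

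\begin{lemma}\label{circle}
Every map of spectra $\Sigma ku\to Z$ is null on $\Omega^\infty$.
\end{lemma}
\begin{proof}
The space $\Omega^\infty\Sigma ku$ is the $p$-completion of the unitary group $U$. Take $T=\Sigma\CP_+$, with the reflection map $T\to U$. By \cite{Mil85} this map has a stable retraction, and we let $s:U\to\Omega^\infty\Sigma^\infty T$ be its adjoint. The composite $U\to\Omega^\infty\Sigma^\infty T\to U$ restricts to the given map on $T$. Now $H^\ast(U;\Z)$ is an exterior algebra whose indecomposables restrict isomorphically to the reduced cohomology of $T$. So the composite is an equivalence, and we have the required section. This is the odd counterpart of Segal's splitting \cite{Seg73}.

It remains to see that $[\Sigma^\infty T,Z]=0$. The space $\Omega^{\infty+1}P$ is a union of components of $\Omega^\infty\bS$, so $[\Sigma^\infty T,P]$ is a subset of $\bS^0(\CP)$. The Segal conjecture for cyclic groups \cite{Rav84} identifies $\bS^0(B\Z/p^k)$ with $A(\Z/p^k)\otimes\Z_p$, where $A$ is the Burnside ring. Since $\CP$ is $p$-adically the colimit of the $B\Z/p^k$, we get
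$$\bS^0(\CP)=\varprojlim_k A(\Z/p^k)\otimes\Z_p .$$
Each transition map sends every nontrivial orbit to $p$ times an orbit, so this limit is $\Z_p\cdot1$. Thus restriction to the bottom cell embeds $[\Sigma^\infty T,P]$ in $\pi_1P$. As $Z$ is a summand of $P$ with $\pi_1Z=0$, we are done.
\end{proof}

\begin{lemma}\label{cyclic}
Every map of spectra $\wt j\to Z$ is null on $\Omega^\infty$.
\end{lemma}
\begin{proof}
Take $T=B\Z/p$, with the maps $\Sigma^\infty T\to\wt\bS\to\wt j$ given by the transfer and the unit. After $p$-completion both have sections on $\Omega^\infty$. For the first this is the Kahn--Priddy theorem \cite{KP72}. For the second it is the classical splitting of the image of $J$ space off $\Omega_0^\infty\bS$ at odd primes \cite[Ch.\ VIII]{May77}.

Every $p$-complete sphere spectrum with an action of $\Z/p$ is equivariantly equivalent to the sphere of a stable vector bundle on $T$. This is proved in \cite{BGHS22}, following work of Castellana. So the $\Z_p$-module $[\Sigma^\infty T,P]$ is generated by the spheres $\bS^{\chi-1}$, for nontrivial complex characters $\chi$. These are all equivalent, because $z\mapsto z^k$ is an equivariant $p$-adic equivalence $S^\chi\to S^{\chi^k}$ for $0<k<p$. Hence
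$$[\Sigma^\infty T,P]=[\Sigma^\infty T,\Sigma j]\oplus[\Sigma^\infty T,Z]$$
is a cyclic $\Z_p$-module, and so is indecomposable. The first summand equals $[\Sigma^\infty T,\Sigma\bJ]$. This contains the coinvariants of the Adams operations on the reduced K-theory of $T$, which are $\Z_p$. So the second summand is zero.
\end{proof}

\begin{proposition}\label{spaces}
The three maps $J$, $\sigma\kappa$ and $\Jt a+\sigma b$ from $\wt K$ to $P$ become homotopic after applying $\Omega^\infty$.
\end{proposition}
\begin{proof}
By (K) and Lemma \ref{split} we have $\wt K=\wt j\oplus\Sigma j\oplus\Sigma ku$, where the middle summand is given by $[u]$. Let $h$ be either $J-\sigma\kappa$ or $\Jt a-\sigma\theta a$. Then $\lg\circ\,h=0$, so $h$ factors through $Z$. Also $h$ vanishes on the middle summand, since $\kappa[u]=1$ and $a[u]=0$. The map $\Omega^\infty h$ is the sum of its restrictions to the three factors of $\Omega^\infty\wt K$, so it is null by Lemmas \ref{circle} and \ref{cyclic}. Therefore, on $\Omega^\infty$,
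$$J\simeq\sigma\kappa=\sigma\theta a+\sigma b\simeq\Jt a+\sigma b.\qedhere$$
\end{proof}

In particular, the image of $J$ on $\pi_i$ for $i\ge2$ maps isomorphically to $\pi_{i-1}L_{K(1)}\bS$, and is zero unless $2p-2$ divides $i$. For the map $J$ of \cite{Cla25} at odd primes, this answers the question left open in the preface of \cite{Cla12}.

\begin{remark}
Carmeli \cite{Car23} shows that maps to $\on{gl}_1\bS$ from a large class of connective spectra depend only on the $L_1$-localization of the source. Our source is already of height one. What we need is the complementary control of the target.
\end{remark}

\section{The twist for vector bundles and for Lie groups}

\begin{theorem}\label{bundles}
Let $p$ be odd, and let $V$ and $V'$ be $\Qp$-vector bundles of rank $d$ on a light condensed anima $X$.
\begin{enumerate}
\item $\bS^V\simeq\Sigma^d\,\bS^{\epsilon(V)}\otimes\bS^{a(V)}\otimes\sigma(b(V))$.
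\item $\bS^V\otimes\bS^{V^\ast}\simeq\Sigma^{2d}\bS^{2a(V)}$, the sphere bundle of the complex class $[V\otimes\Cp]$.
\item The following are equivalent:
\begin{enumerate}
\item $\bS^V\simeq\bS^{V'}$;
\item $L_{K(1)}\bS^V\simeq L_{K(1)}\bS^{V'}$;
\item $\epsilon(V)=\epsilon(V')$ and $\theta a(V)+b(V)=\theta a(V')+b(V')$.
\end{enumerate}
\end{enumerate}
\end{theorem}
\begin{proof}
The sheaf $\Sigma^{-d}\bS^V$ is locally trivial because $V$ is. By Lemma \ref{classify} it is classified by a pair. The first entry is $\epsilon(V)$, by the description of the homology of $\bS^V$ in \cite[\S10]{Cla25}. Call the second entry $x(V)\in P^0(X)$. This is a stable class, and on discrete groups it is $J\langle V\rangle$. By Proposition \ref{spaces} and Lemma \ref{rigid},
$$x(V)=\Jt a(V)+\sigma b(V)=\sigma\bigl(\theta a(V)+b(V)\bigr)$$
for all $X$ and $V$. The first equality is part 1, and part 2 follows from it by Lemma \ref{symmetry}.

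In part 3, the second equality shows that (c) implies (a), and clearly (a) implies (b). Given (b), Lemma \ref{classify} for $R=\bJ$ shows that $\epsilon(V)=\epsilon(V')$ and that $x(V)$ and $x(V')$ have the same image in $P_\bJ^0(X)$. By (R) they then have the same logarithm. Since $\lg\circ\,\sigma=\on{id}$, this is (c).
\end{proof}

We arrive at the main theorem.

\begin{theorem}\label{main}
Let $p$ be odd, and let $G$ be a $p$-adic Lie group of dimension $d$ with adjoint representation $\fg$.
\begin{enumerate}
\item There is an equivalence of sheaves on $BG$
$$\omega_G\simeq\Sigma^d\,\bS^{\epsilon(\fg)}\otimes\bS^{a(\fg)}\otimes\sigma(b(\fg)).$$
\item If $\fg\cong\fg^\ast$ as representations of $G$, then $\epsilon(\fg)$ is a sign character and
$$\omega_G\simeq\Sigma^d\,\bS^{\epsilon(\fg)}\otimes\bS^{a(\fg)}.$$
So $\omega_G$ is the value of the classical J-homomorphism on a virtual real vector bundle with $p$-adic coefficients.
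\item We have $\omega_G\simeq\Sigma^d\bS$ if and only if this holds after $K(1)$-localization, if and only if $\epsilon(\fg)=0$ and $\theta a(\fg)+b(\fg)=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Clausen's theorem \cite[\S10]{Cla25} we have $\omega_G\simeq\bS^\fg$, so parts 1 and 3 follow from Theorem \ref{bundles}. In part 2, Lemma \ref{symmetry} gives $2\epsilon(\fg)=0$ and $2b(\fg)=0$. Hence $b(\fg)=0$, as $p$ is odd. For a sign character $\epsilon$, the sheaf $\Sigma\bS^\epsilon$ is the sphere of the corresponding real line bundle.
\end{proof}

\begin{corollary}
If $\fg\cong\fg^\ast$ and $\epsilon(\fg)=0$, then $\omega_G$ is complex orientable: $MU\otimes\omega_G\simeq\Sigma^d\ul{MU}$ as sheaves of $MU$-modules on $BG$.
\end{corollary}
\begin{proof}
The class $a(\fg)$ is the realification of the complex class $\frac12([\fg\otimes\Cp]-d)$, and the composite $\wt{ku}\to P\to P_{MU}$ is null. Apply Lemma \ref{classify} with $R=MU$.
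\end{proof}

\begin{example}\label{needed}
Self-duality cannot be dropped, even when $\det\fg$ is trivial. Take $G=\Qp^m\rtimes\SL_m(\Qp)$. We claim that for large $m$ the class $x(\fg)$ is not in the image of $\Jt$.

Suppose otherwise. Restrict to $\SL_m(\Qp)$ and discard the self-dual summand $\mathfrak{sl}_m$. We find that the class $x(V)$ of the standard representation lifts to $\wt{ko}^0(B\SL_m(\Qp)^\delta)$ for infinitely many $m$, hence for all $m$. The sets of lifts are compact, so the lifts can be chosen compatibly. Then $J$ lifts to $\Omega^\infty\wt{ko}$ on the $p$-completion of $B\SL_\infty(\Qp)^+$. But $J$ is injective on the summand $\pi_{2p-2}\Sigma j=\Z/p$ of $\pi_{2p-2}K$, while $\pi_{2p-2}ko$ is torsion-free. This is a contradiction.
\end{example}

\begin{remark}
Since $X$ is arbitrary in Theorem \ref{bundles}, the same formula computes the twist for families of Lie groups. These are linearized in \cite[\S10]{Cla25} over ``$!$-good'' stacks, and Kaminski \cite{Kam26} has shown that every smooth $p$-adic analytic Artin stack is $!$-good.
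\end{remark}

\section{A Chern class on the two towers}

Let $D$ be the division algebra over $\Qp$ of invariant $1/n$, and let $W$ be the $n$-dimensional representation of $D^\times$ over $\Cp$. We will show that $s_{p-1}(W)$ is nonzero on $\cO_D^\times$ when $n\geq p-1$. This group has no $p$-torsion unless $p-1$ divides $n$, so we compare it with $\Gamma=\GL_n(\Z_p)$, which does. The idea of carrying cohomology classes of $\cO_D^\times$ across the two towers comes from \cite{BSSW24}; see also \cite{BMR26}.

For $I\subset\{1,\dots,n-1\}$, let $\mathcal F_I$ be the compact $p$-adic manifold of flags in $\Qp^n$ whose members have the dimensions listed in $I$. For $0\le k\le n-1$, the generalized Steinberg representation $\St_k$ over $\Fp$ has a resolution \cite[\S6]{SS91}
$$0\to\Fp\to\bigoplus_{|I|=1}\on{Cont}(\mathcal F_I,\Fp)\to\dots\to\bigoplus_{|I|=k}\on{Cont}(\mathcal F_I,\Fp)\to\St_k\to0,$$
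where $I$ runs over subsets of $\{1,\dots,k\}$. Let $\St_k^\ast$ be the profinite dual.

\begin{lemma}\label{steinberg}
We have $H^i(\Gamma;\St_k^\ast)=0$ for $i<k$.
\end{lemma}
\begin{proof}
Dualizing gives a right resolution of $\St_k^\ast$. It has $\Fp$ in degree $k$, and sums of modules $\Fp[[\mathcal F_I]]$ with $I\ne\emptyset$ in lower degrees. For such $I$ we have $\dim\mathcal F_I\ge n-1\ge k$. So it suffices to show that $H^i(\Gamma;\Fp[[\mathcal F_I]])=0$ for $i<\dim\mathcal F_I$.

By the Hochschild--Serre spectral sequence we may replace $\Gamma$ by an open normal uniform subgroup $N$. Then $\mathcal F_I$ is a finite union of open orbits $N/N'$. Poincar\'e duality \cite{Laz65} and Shapiro's lemma give
$$H^i(N;\Fp[[N/N']])\cong H_{n^2-i}(N';\Fp).$$
As $N'$ is torsion-free, this vanishes when $n^2-i>\dim N'=n^2-\dim\mathcal F_I$.
\end{proof}

Let $\cH$ be Drinfeld's space over $\Cp$, the complement in $\mathbb P^{n-1}$ of the $\Qp$-rational hyperplanes. We form the quotient $\cH/\Gamma$ as a v-stack.

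\begin{lemma}\label{inject}
The map $H^{2p-2}(\Gamma;\Fp)\to H^{2p-2}(\cH/\Gamma;\Fp)$ is injective.
\end{lemma}
\begin{proof}
Let $(U_m)$ be the standard exhaustion of $\cH$ by $\Gamma$-stable affinoids defined over $\Qp$. Colmez--Dospinescu--Nizio{\l} \cite[Thm.\ 1.1]{CDN21} prove that there are topological isomorphisms
$$H^k(\cH;\Fp)\cong\St_k^\ast(-k),$$
equivariant for $\Gamma\times\on{Gal}(\overline{\mathbb Q}_p/\Qp)$, and that the left side vanishes for $k\ge n$. The topology on the left comes from $R\Gamma(\cH)=R\varprojlim R\Gamma(U_m)$, with discrete terms.

We first restate this in terms of towers. Since the cohomology is Hausdorff, the towers $(H^k(U_m;\Fp))_m$ have vanishing $\lim^1$. Their terms are countable, because $\cO(U_m)$ is separable and so the affinoid \'etale site of $U_m$ is essentially countable. A tower of countable groups with vanishing $\lim^1$ is Mittag-Leffler \cite{Gra66}. The limit here is compact, so the stable images are finite. Thus $(H^k(U_m;\Fp))_m$ is pro-isomorphic to the tower of finite quotients of $\St_k^\ast(-k)$.

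Now regard the Hochschild--Serre spectral sequences
$$E_2^{i,k}=H^i(\Gamma;H^k(U_m;\Fp))\Rightarrow H^{i+k}(U_m/\Gamma;\Fp)$$
as one spectral sequence of pro-groups. Then $E_2^{i,k}$ is pro-isomorphic to a tower of finite groups with limit $H^i(\Gamma;\St_k^\ast)(-k)$, and the bottom row is constant with value $H^\ast(\Gamma;\Fp)$.

The differentials which end at $E^{2p-2,0}$ start at $E^{2p-3-k,k}$, with $1\le k\le2p-3$. They commute with the Galois group, which acts on row $k$ through the $(-k)$-th power of the mod $p$ cyclotomic character. So they vanish, except possibly for $k=p-1$. In that case the source $E^{p-2,p-1}$ is pro-zero, by Lemma \ref{steinberg} if $p-1\le n-1$ and trivially otherwise. Hence $H^{2p-2}(\Gamma;\Fp)$ injects into $H^{2p-2}(U_m/\Gamma;\Fp)$ for large $m$, which proves the lemma.
\end{proof}

\begin{proposition}\label{chern}
If $n\ge p-1$, then $s_{p-1}(W)\ne0$ in $H^{2p-2}(\cO_D^\times;\Fp)$.
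\end{proposition}
\begin{proof}
First we extend $s_{p-1}$ to a vector bundle $\mathcal E$ of rank $d$ on a v-stack $Y$ over $\Cp$. For each affinoid perfectoid $\on{Spa}(R,R^+)$ over $Y$, the bundle gives a map from $\on{Spec}R$ to the algebraic stack $B\GL_d$ over $\Cp$. So we get natural maps
$$R\Gamma_{et}(B\GL_d;\Fp)\to R\Gamma_{et}(\on{Spec}R;\Fp)\to R\Gamma(\on{Spa}(R,R^+);\Fp).$$
Taking the limit over $R$, the universal power sum defines $s_{p-1}(\mathcal E)\in H^{2p-2}(Y;\Fp)$. The same construction for a parabolic subgroup of $\GL_d$ shows that this class is additive in short exact sequences.

Applied to the affinoids $\on{Spa}\on{Cont}(S,\Cp)$, which have the cohomology of the profinite sets $S$, the construction gives a stable class. On discrete groups this is the class of Example \ref{classes}, by the comparison of \'etale and singular cohomology. By Lemma \ref{rigid} the two classes agree in general.

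Now let $\mathcal M$ be the height zero part of the Lubin--Tate space at infinite level over $\Cp$. By the isomorphism of the two towers \cite[\S\S6--7]{SW13}, it is a $\Gamma$-equivariant $\cO_D^\times$-torsor over $\cH$. So $Y=\cH/\Gamma$ maps to the classifying stacks of both $\Gamma$ and $\cO_D^\times$. Let $H$ be the universal $p$-divisible group. Its rational Tate module is the standard representation $V$ of $\Gamma$, and the Dieudonn\'e module of its special fiber becomes $W$ over $\Cp$. (Other conventions replace these by their duals, which does not change $s_{p-1}$.) The Hodge--Tate and Hodge filtrations give exact sequences on $Y$:
\begin{gather*}
0\to\on{Lie}(H)(1)\to V\otimes\cO\to\on{Lie}(H^\vee)^\ast\to0,\\
0\to\on{Lie}(H^\vee)^\ast\to W\otimes\cO\to\on{Lie}(H)\to0 .
\end{gather*}
The Tate twist is trivial over $\Cp$. So $s_{p-1}(V\otimes\Cp)$ and $s_{p-1}(W)$ have the same pullback to $Y$.

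Since $n\ge p-1$, the group $\Gamma$ contains a copy of $\Z/p$ acting on $V$ as $\Qp(\zeta_p)$ plus a trivial representation. If $t$ generates $H^2(\Z/p;\Fp)$, then $s_{p-1}(V\otimes\Cp)$ restricts to
$$\sum_{i=1}^{p-1}(it)^{p-1}=-t^{p-1}\neq0 .$$
By Lemma \ref{inject}, the common pullback to $Y$ is nonzero. Hence so is $s_{p-1}(W)$.
\end{proof}

\section{Application to the Morava stabilizer group}

Recall that $\Gn=\cO_D^\times\rtimes\on{Gal}(\mathbb F_{p^n}/\Fp)$, where Frobenius acts as conjugation by a uniformizer. So $\Gn$ acts on $\fg=D$ by inner automorphisms. These have determinant one and preserve the reduced trace form. Theorem \ref{main} therefore gives
$$\omega_{\Gn}\simeq\Sigma^{n^2}\bS^{a(\fg)} .$$
On $\cO_D^\times$ we have $\fg\otimes\Cp=W\otimes W^\ast$. Moreover $W^{\oplus n}$ is defined over $\Qp$, being the action of $\cO_D^\times$ on $D$ by left multiplication. So when $p\nmid n$, Lemma \ref{symmetry} shows that
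\begin{equation}\label{invariance}
\psi^k[W]=[W]\ \text{ for }k\in\Z_p^\times,\qquad s_i(W)=0\ \text{ for }0<i<p-1,
\end{equation}
and likewise for $W^\ast$.

\begin{lemma}\label{small}
Let $W'$ be a $\Cp$-vector bundle of rank $n\le p-2$ on $X$. If $w=[W']$ is fixed by $\psi^k$ for $0<k<p$, then $w=n$.
\end{lemma}
\begin{proof}
Newton's identities give $[\Lambda^kW']=\binom wk$ for $k<p$. Taking $k=n+1$, we find
$$w(w-1)\cdots(w-n)=0.$$
Locally on $X$ we have $w=n$. So for $0\le i<n$, the element $w-i$ is locally a unit, and hence a unit.
\end{proof}

\begin{theorem}\label{morava}
Let $p$ be odd. Then $\omega_{\Gn}\simeq\Sigma^{n^2}\bS$ if and only if $n\le p-2$. If $n\geq p-1$ and $p\nmid n$, then $\omega_{\Gn}$ is already nontrivial on $\cO_D^\times$.
\end{theorem}
\begin{proof}
Suppose $n\le p-2$. By \eqref{invariance} and Lemma \ref{small}, on $\cO_D^\times$ we have $[\fg\otimes\Cp]=[W][W^\ast]=n^2$. This subgroup has index $n$, which is prime to $p$. By the transfer, the same identity holds on $\Gn$. Since $\wt{ko}^0(X)$ injects into $KO^0(X)$, we get $a(\fg)=0$, and the twist is trivial.

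For the converse we use Wu classes. These record the action of the Steenrod powers on the mod $p$ Thom class, and they vanish in positive degrees for a trivial sphere bundle. A complex vector bundle with Chern roots $y_i$ has total Wu class $\prod(1+y_i^{p-1})$, so its first Wu class is $s_{p-1}$. By part 2 of Theorem \ref{bundles} and Lemma \ref{rigid}, the first Wu class of $\omega_{\Gn}^{\otimes2}\simeq\bS^{\fg}\otimes\bS^{\fg^\ast}$ is $s_{p-1}(\fg\otimes\Cp)$.

Suppose $n\ge p-1$ and $p\nmid n$. On $\cO_D^\times$, Example \ref{classes} and \eqref{invariance} give
$$s_{p-1}(\fg\otimes\Cp)=s_{p-1}(W\otimes W^\ast)=2n\,s_{p-1}(W).$$
This is nonzero by Proposition \ref{chern}.

Finally suppose $p\mid n$, and restrict to the subgroup $\Z/p$ of $\on{Gal}(\mathbb F_{p^n}/\Fp)$. By the normal basis theorem, $\fg$ is a sum of $n^2/p$ regular representations. So the total Wu class of $\omega_{\Gn}^{\otimes2}$ restricts to $(1+t^{p-1})^{(p-1)n^2/p}$, which is not $1$.
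\end{proof}

Let $\mathbb E_n$ be Morava E-theory, viewed as a sheaf on $B\Gn$. It is shown in \cite[\S14]{Cla25}, following \cite{BGHS22}, that $\mathbb E_n\simeq\ul{\on{map}}(\mathbb E_n,L_{K(n)}\omega_{\Gn})$. Theorem \ref{morava} now gives the following.

\begin{corollary}
For $n\le p-2$ there is a continuously $\Gn$-equivariant equivalence
$$\ul{\on{map}}(\mathbb E_n,L_{K(n)}\bS)\simeq\Sigma^{-n^2}\mathbb E_n .$$
\end{corollary}

\begin{remark}
The corollary fails for $n=p-1$, by the computations for finite subgroups in \cite{BGHS22}. For $n\ge p$, Theorem \ref{morava} shows that the dualizing sphere is nontrivial, but we have not determined whether it remains so after tensoring with $\mathbb E_n$.
\end{remark}

\begin{thebibliography}{BGHS22}
\small
\bibitem[BGHS22]{BGHS22} A. Beaudry, P. Goerss, M. Hopkins, V. Stojanoska, \emph{Dualizing spheres for compact $p$-adic analytic groups and duality in chromatic homotopy}, Invent. Math. 229 (2022).
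\bibitem[BM94]{BM94} M. B\"okstedt, I. Madsen, \emph{Topological cyclic homology of the integers}, Ast\'erisque 226 (1994).
\bibitem[BM19]{BM19} A. Blumberg, M. Mandell, \emph{The homotopy groups of the algebraic K-theory of the sphere spectrum}, Geom. Topol. 23 (2019).
\bibitem[BMR+26]{BMR26} T. Barthel, L. Mann, R. Ray, T. Schlank, A. Senger, J. Weinstein, X. Zhou, \emph{On the chromatic splitting conjecture in coheight 1}, arXiv:2611.27879.
\bibitem[BSSW24]{BSSW24} T. Barthel, T. Schlank, N. Stapleton, J. Weinstein, \emph{On the rationalization of the $K(n)$-local sphere}, arXiv:2402.00960.
\bibitem[Car23]{Car23} S. Carmeli, \emph{On the non-existence of J-homomorphisms of higher height}, arXiv:2309.12734.
\bibitem[CDN21]{CDN21} P. Colmez, G. Dospinescu, W. Nizio{\l}, \emph{Integral $p$-adic \'etale cohomology of Drinfeld symmetric spaces}, Duke Math. J. 170 (2021).
\bibitem[Cla12]{Cla12} D. Clausen, \emph{$p$-adic J-homomorphisms and a product formula}, arXiv:1110.5851.
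\bibitem[Cla25]{Cla25} D. Clausen, \emph{Duality and linearization for $p$-adic Lie groups}, arXiv:2506.18174.
\bibitem[DM98]{DM98} W. Dwyer, S. Mitchell, \emph{On the K-theory spectrum of a ring of algebraic integers}, K-Theory 14 (1998).
\bibitem[Gab92]{Gab92} O. Gabber, \emph{K-theory of Henselian local rings and Henselian pairs}, Contemp. Math. 126 (1992).
\bibitem[Gra66]{Gra66} B. Gray, \emph{Spaces of the same $n$-type, for all $n$}, Topology 5 (1966).
\bibitem[Gro68]{Gro68} A. Grothendieck, \emph{Classes de Chern et repr\'esentations lin\'eaires des groupes discrets}, in Dix expos\'es sur la cohomologie des sch\'emas (1968).
\bibitem[HM03]{HM03} L. Hesselholt, I. Madsen, \emph{On the K-theory of local fields}, Ann. of Math. 158 (2003).
\bibitem[Kam26]{Kam26} A. Kaminski, \emph{Local structure of smooth $p$-adic analytic Artin stacks}, arXiv:2603.00733.
\bibitem[KP72]{KP72} D. Kahn, S. Priddy, \emph{Applications of the transfer to stable homotopy theory}, Bull. Amer. Math. Soc. 78 (1972).
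\bibitem[Laz65]{Laz65} M. Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).
\bibitem[May77]{May77} J. P. May, with F. Quinn, N. Ray and J. Tornehave, \emph{$E_\infty$ ring spaces and $E_\infty$ ring spectra}, Lecture Notes in Math. 577 (1977).
\bibitem[Mil85]{Mil85} H. Miller, \emph{Stable splittings of Stiefel manifolds}, Topology 24 (1985).
\bibitem[Rav84]{Rav84} D. Ravenel, \emph{The Segal conjecture for cyclic groups and its consequences}, Amer. J. Math. 106 (1984).
\bibitem[Rez06]{Rez06} C. Rezk, \emph{The units of a ring spectrum and a logarithmic cohomology operation}, J. Amer. Math. Soc. 19 (2006).
\bibitem[Seg73]{Seg73} G. Segal, \emph{The stable homotopy of complex projective space}, Quart. J. Math. 24 (1973).
\bibitem[SS91]{SS91} P. Schneider, U. Stuhler, \emph{The cohomology of $p$-adic symmetric spaces}, Invent. Math. 105 (1991).
\bibitem[Sus84]{Sus84} A. Suslin, \emph{On the K-theory of local fields}, J. Pure Appl. Algebra 34 (1984).
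\bibitem[SW13]{SW13} P. Scholze, J. Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013).
\end{thebibliography}

\end{document}
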